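\documentclass[12pt]{article}
\usepackage{latexsym,amssymb,amsfonts,amsmath,amsthm}
\usepackage{hyperref}

\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}{Proposition}[section]
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}{Corollary}[section]
\theoremstyle{remark}
\newtheorem{remark}{Remark}[section]

\newcommand{\e}{\varepsilon}
\newcommand{\R}{\mathbb{R}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\EE}{\mathbb{E}}
\newcommand{\U}{\mathcal{U}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\Fl}{\mathrm{Fl}}
\newcommand{\Gr}{\mathrm{Gr}}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator{\Var}{Var}

\title{Instability of anharmonic systems in any dimension under small friction and small additive noise}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

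\begin{abstract}
We study the top Lyapunov exponent $\lambda(\e)$ of the Langevin equation $\ddot x+\e^2\beta\dot x+\nabla\U(x)=\e\sigma\dot W_t$ with any finite number of degrees of freedom. We prove that $\lambda(\e)/\e^2\to+\infty$ as $\e\to0$, at every temperature, for every real analytic confining potential whose heat capacity is not identically that of a harmonic oscillator. Nothing is assumed about the underlying Hamiltonian dynamics. The result covers all non-quadratic polynomials of at least quadratic growth, Lennard-Jones particle systems, and convex Fermi--Pasta--Ulam--Tsingou chains in which only one end particle feels the friction and the noise. When there is a family of KAM tori of positive measure we prove $\lambda(\e)\ge c\,\e^{2/3}$, and the power $2/3$ is best possible.
\end{abstract}

\noindent Keywords: Langevin equation, Lyapunov exponent, Hamiltonian system, relative entropy, mean action, KAM tori.\\
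2020 Mathematics Subject Classification: 37H15, 60H10, 37J40, 82C31.

\section{Introduction}\label{sec intro}

The Langevin equation
\begin{equation}\label{langevin}
\ddot x_t+\e^2\beta\dot x_t+\nabla\U(x_t)=\e\sigma\dot W_t
\end{equation}
describes a mechanical system with $d\ge1$ degrees of freedom in weak contact with a heat bath at inverse temperature $\theta>0$. Here $W_t$ is a standard Brownian motion in $\R^r$, the $d\times r$ matrix $\sigma$ has linearly independent columns $\sigma_1,\dots,\sigma_r$, and $\beta=\theta\sigma\sigma^T/2$. To allow for periodic boundary conditions and singular interactions, we take the configuration space $Q$ to be a connected open subset of $\R^d/\Lambda$, where $\Lambda$ is a discrete subgroup of $\R^d$, possibly $\{0\}$.

On the phase space $M=Q\times\R^d$, of dimension $n=2d$, the process $z_t=(x_t,y_t)$ satisfies
\begin{equation}\label{sde}
\begin{split}
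dx_t&=y_t\,dt\\
dy_t&=\bigl(-\nabla\U(x_t)-\e^2\beta y_t\bigr)dt+\e\sigma\,dW_t.
\end{split}
\end{equation}
Write
$$
H(x,y)=\U(x)+\frac{|y|^2}{2},\qquad X(x,y)=\begin{bmatrix}y\\-\nabla\U(x)\end{bmatrix},\qquad V_j=\begin{bmatrix}0\\\sigma_j\end{bmatrix},
$$
and let $\Phi_t$ be the Hamiltonian flow generated by $X$. We make two assumptions.
\begin{itemize}
\item[(H1)] The potential $\U$ is real analytic on $Q$, the sets $\{\U\le h\}$ are compact, and $\int_Q(1+\|D^2\U\|)e^{-\theta\U}dx<\infty$. There is no $e\ne0$ with $e\cdot\nabla\U\equiv0$.
\item[(H2)] (a) The vector fields $\ad_X^kV_j$, $k\ge0$, $1\le j\le r$, span $\R^n$ at every point. (b) The real Lie algebra generated by $X,V_1,\dots,V_r$ contains all constant vector fields.
\end{itemize}
The last condition in (H1) is automatic if $\Lambda=\{0\}$; see also Remark \ref{rem transl}. Since $[V_j,X]=(\sigma_j,0)$, assumption (H2) is automatic if $\sigma$ is invertible.

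The Gibbs measure $\mu$, with density $\rho=Ce^{-\theta H}$, is invariant and ergodic for \eqref{sde}, see Lemma \ref{lem basic}. The derivative $A_t$ of $z_t$ with respect to $z_0$ solves
\begin{equation}\label{A}
\dot A_t=\bigl(DX(z_t)-\e^2B\bigr)A_t,\qquad DX=\begin{bmatrix}0&I\\-D^2\U&0\end{bmatrix},\qquad B=\begin{bmatrix}0&0\\0&\beta\end{bmatrix},
\end{equation}
with $A_0=I$. For every starting point the limit
\begin{equation}\label{lam}
\lambda(\e)=\lim_{t\to\infty}\frac1t\log\|A_t\|
\end{equation}
exists almost surely and has the same non-random value. This is the top Lyapunov exponent. Its sign decides whether nearby solutions driven by the same noise approach each other or separate. Synchronization of such solutions is a known effect in molecular dynamics, see Uberuaga, Anghel and Voter \cite{UAV}.

A damped harmonic oscillator has $\lambda(\e)<0$. For $d=1$ and $\U(x)=ax^2/2+bx^4/4$ with $a,b>0$, Baxendale \cite{Bax26} recently proved that $\lambda(\e)\sim\overline\lambda\e^{2/3}$ with $\overline\lambda>0$, as had been asserted by Arnold, Imkeller and Sri Namachchivaya \cite{AIN04}. His proof, like the earlier work of Baxendale and Goukasian \cite{BG02}, averages around the closed orbits of $\Phi_t$. Lam and Kurchan \cite{LK} obtain the same power of $\e$ by a formal calculation for integrable systems in higher dimensions. For a general potential with $d\ge2$, however, no description of the orbits of $\Phi_t$ is available. In this paper we show that none is needed: instability for small $\e$ can be read off from the volumes of the sets $\{\U\le h\}$.

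\subsection{Main results}\label{sec main}

Let $h_0=\min\U$. We say that $\U$ \emph{obeys the Dulong--Petit law} if there is a constant $c$ such that
\begin{equation}\label{DP}
\vol\{x\in Q:\U(x)\le h\}=c\,(h-h_0)^{d/2}\qquad\mbox{for all }h\ge h_0.
\end{equation}
Equivalently, $\int_Me^{-sH}dz$ is a constant multiple of $s^{-d}e^{-sh_0}$. This says that the heat capacity is exactly $d$ at every temperature, as it is for $d$ harmonic oscillators. Let $L(x,y)=|y|^2/2-\U(x)$ be the Lagrangian.

\begin{theorem}\label{thm main}
Assume {\rm(H1)} and {\rm(H2)}. Then
\begin{equation}\label{chaos}
\lim_{\e\to0}\frac{\lambda(\e)}{\e^2}=+\infty,
\end{equation}
and in particular $\lambda(\e)>0$ for all small $\e>0$, unless all three of the following hold.

{\rm(i)} The flow $\Phi_t$ has pure point spectrum on $L^2(\mu)$.

{\rm(ii)} The time average of $L$ equals $-h_0$ along almost every orbit of $\Phi_t$.

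{\rm(iii)} The potential $\U$ obeys the Dulong--Petit law.
\end{theorem}

Condition (iii) involves no dynamics, and it is usually easy to see that it fails.

\begin{corollary}\label{cor poly}
Let $\sigma$ be invertible, and let $\U$ be a polynomial on $\R^d$ with $\U(x)\ge c|x|^2-C$ for some $c,C>0$. If $\U$ has degree $2$ then $\lambda(\e)<0$ for all $\e>0$. Otherwise \eqref{chaos} holds.
\end{corollary}

\begin{corollary}\label{cor cases}
Assume {\rm(H1)} and {\rm(H2)}. Then \eqref{chaos} holds in each of these cases.

{\rm(a)} $Q=\R^d$, and $\U(x)/|x|^2$ tends to $\infty$ or to $0$ as $|x|\to\infty$.

{\rm(b)} $Q$ has finite volume.

{\rm(c)} $D^2\U$ is singular at some global minimum of $\U$.
\end{corollary}

Case (a) includes the Fermi--Pasta--Ulam--Tsingou chain
\begin{equation}\label{chain}
\U(x)=\sum_{i=0}^dp(x_{i+1}-x_i),\qquad x_0=x_{d+1}=0,
\end{equation}
of any length, where $p$ is a polynomial of degree at least $4$ with $p''>0$. By Lemma \ref{lem chain} it is enough that friction and noise act on the first particle alone. Case (b), together with Remark \ref{rem transl}, includes any number $N\ge2$ of Lennard-Jones particles in a three-dimensional periodic box, at any density. Case (c) includes $N\ge2$ particles in an isotropic harmonic trap in $\R^3$ with Lennard-Jones or repulsive Coulomb interaction, because the minima are degenerate by rotational symmetry.

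Our second theorem gives a rate. We say that $\Phi_t$ has a \emph{KAM family} if there are an open set $D\subset\R^d$, a compact set $\mathcal C\subset D$ of positive Lebesgue measure and a $C^\infty$ embedding $\Psi:\T^d\times D\to M$ such that
\begin{equation}\label{KAM}
\Phi_t(\Psi(\varphi,\omega))=\Psi(\varphi+t\omega,\omega)\qquad\mbox{for }\varphi\in\T^d,\ \omega\in\mathcal C,\ t\in\R.
\end{equation}
No condition is placed on the rest of phase space.

\begin{theorem}\label{thm rate}
Assume {\rm(H1)} and {\rm(H2)}, and that $\Lambda=\{0\}$ or $\sigma$ is invertible. If $\Phi_t$ has a KAM family then
\begin{equation}\label{rate}
\liminf_{\e\to0}\e^{-2/3}\lambda(\e)>0.
\end{equation}
In particular \eqref{rate} holds in each of these cases.

{\rm(a)} $Q=\R^d/\Lambda$ is a compact torus.

{\rm(b)} $\U$ has a non-degenerate local minimum at which the frequencies $\alpha$ have no resonance of order at most $4$ and the Birkhoff normal form $\alpha\cdot I+\frac12I\cdot\Gamma I$ has $\det\Gamma\ne0$.
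\end{theorem}

The condition in (b) is open and dense in the $4$-jet of $\U$ at the minimum. The power $2/3$ cannot be improved in any dimension, as one sees by applying \cite{Bax26} to $d$ uncoupled oscillators. Theorem \ref{thm main} gives no rate of divergence in \eqref{chaos}, and neither theorem is uniform in $d$.

For $d=1$ the law \eqref{DP} says that $\U$ is a single well in which all oscillations have the same period. Remark \ref{rem iso} gives a non-quadratic potential of this kind for which \eqref{chaos} fails. So the exceptional case in Theorem \ref{thm main} cannot be reduced to linear equations.

The closest earlier result in high dimensions is that of Bedrossian, Blumenthal and Punshon-Smith \cite{BBPS}, who prove \eqref{chaos} for ``Euler-like'' systems with bilinear drift; see also \cite{BPS} and \cite{BW}. Assuming a H\"ormander condition on the sphere bundle, they show that if \eqref{chaos} fails then the noiseless projective flow has an invariant density. They exclude this by using the shear between energy surfaces that comes from the homogeneity of the drift. They name weakly damped many-particle systems as a class for which their methods of checking the H\"ormander condition are likely to be inadequate. We keep their plan of compactness followed by rigidity. In our setting there is no scaling symmetry and no known shear, and we do not assume hypoellipticity on the sphere bundle.

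\subsection{Structure of the paper}

In Section \ref{sec entropy} we show that $\lambda(\e)/\e^2$ controls the derivatives, in the directions $V_j$, of a stationary measure for the induced process on flags. This is a weak form of the Fisher information identity of \cite{BBPS}, which descends from the entropy formulas of Furstenberg \cite{Fur} and Baxendale \cite{Bax89}. We prove it by time reversal, in the manner of F\"ollmer \cite{Fol}, so that no densities are needed.

In Sections \ref{sec limit} and \ref{sec bound} we suppose that \eqref{chaos} fails and let $\e\to0$. We conclude that $D\Phi_t(z)$ is bounded uniformly in $t$ whenever $z$ and $\Phi_t(z)$ avoid a set of small Sobolev capacity. The main new step is in Section \ref{sec action}, where we show that such a bound forces the mean action to be constant. Section \ref{sec proof} assembles the proof of Theorem \ref{thm main}. Section \ref{sec KAM} proves Theorem \ref{thm rate} and does not depend on Sections \ref{sec limit}--\ref{sec proof}. Basic properties of \eqref{sde} and the Lie bracket calculations are in Appendix \ref{sec appendix}.

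Assumptions (H1) and (H2) are in force throughout. We write $Y.f$ for the derivative of a function $f$ along a vector field $Y$.

\section{An entropy inequality}\label{sec entropy}

Let $\Fl$ be the compact manifold of complete flags in $\R^n$. For a matrix $C$ let $C^\sharp$ be the vector field generating the action of $e^{sC}$ on $\Fl$. We use the same notation on projective spaces, Grassmannians and their products. A vector field $Y$ on $M$ has the lift $\widetilde Y=Y+(DY)^\sharp$ to $M\times\Fl$. Lifting preserves Lie brackets, and $\widetilde V_j=V_j$. Put
$$
V_j^\dagger f=V_j.f-\theta(\sigma_j\cdot y)f=\rho^{-1}V_j.(\rho f).
$$
For $\xi_0\in\Fl$ and $\xi_t=A_t\xi_0$, the process $(z_t,\xi_t)$ has generator
\begin{equation}\label{gen}
\mathcal L_\e f=\widetilde X.f-\e^2B^\sharp.f+\frac{\e^2}2\sum_{j=1}^rV_j^\dagger(V_j.f).
\end{equation}
Since $\|A_t\|^n\ge\det A_t=\exp(-\e^2t\tr\beta)$, we may define $K_\e\ge0$ by
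\begin{equation}\label{K}
K_\e^2=n(n-1)\left(\frac{n\lambda(\e)}{\e^2}+\tr\beta\right).
\end{equation}

\begin{proposition}\label{prop entropy}
For each $\e>0$ there is a probability measure $\nu_\e$ on $M\times\Fl$, with marginal $\mu$ on $M$, such that for all $f\in C_c^\infty(M\times\Fl)$
\begin{align}
\left|\int V_j^\dagger f\,d\nu_\e\right|&\le K_\e\|f\|_{L^2(\nu_\e)},\qquad1\le j\le r,\label{F1}\\
\left|\int\widetilde X.f\,d\nu_\e\right|&\le\e^2\|B^\sharp.f\|_\infty+\e^2K_\e\sum_{j=1}^r\|V_j.f\|_\infty.\label{F2}
\end{align}
\end{proposition}

\begin{proof}
Let $m$ be the rotation invariant probability on $\Fl$, and let $J_A(\xi)$ be the Jacobian with respect to $m$ of the action of an invertible matrix $A$. In orthonormal bases adapted to $\xi$ and $A\xi$, the matrix $A$ is triangular with diagonal entries $a_1,\dots,a_n$, and $J_A(\xi)=\prod_{i<l}|a_l/a_i|$. We have $\|A^{-1}\|^{-1}\le|a_i|\le\|A\|$ and $\|A^{-1}\|\le\|A\|^{n-1}/|\det A|$. Therefore
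\begin{equation}\label{Jac}
|\log J_A(\xi)|\le\frac{n(n-1)}2\bigl(n\log\|A\|-\log|\det A|\bigr).
\end{equation}

Under $\PP$ let $z_0$, $\xi_0$ and $W$ be independent, with $z_0\sim\mu$ and $\xi_0\sim m$. Fix $T>0$ and define the equivalent probability $d\widehat\PP=J_{A_T}(\xi_0)\,d\PP$. Under $\widehat\PP$ the law of $(z_0,W)$ is unchanged, and the final flag $\xi_T$ has law $m$ and is independent of $(z_0,W)$.

By Lemma \ref{lem basic} the process $\widehat z_s=(x_{T-s},-y_{T-s})$, $0\le s\le T$, has the same law as $z$. Substitution shows that it solves \eqref{sde} with $W$ replaced by
$$
\widehat W_s=W_T-W_{T-s}-\e\theta\int_{T-s}^T\sigma^Ty_t\,dt.
$$
As $\sigma$ is injective, $\widehat W$ is the same functional of $\widehat z$ as $W$ is of $z$. So under $\widehat\PP$ it is a Brownian motion for the filtration generated by $\xi_T$ and $\widehat z$. The process $\xi_{T-s}=A_{T-s}A_T^{-1}\xi_T$ is adapted to this filtration. Write $f_t=f(z_t,\xi_t)$, and form the It\^o integral $\mathcal I=\int_0^Tf_{T-s}\,d\widehat W^j_s$ under $\widehat\PP$. Since $f$ is bounded,
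$$
\EE\left[J_{A_T}(\xi_0)\exp\left(\mathcal I-\frac12\int_0^Tf_t^2dt\right)\right]=1.
$$
In forward time the Riemann sums for $\mathcal I$ evaluate $f_t$ at right endpoints, and they converge in probability under both measures. Under $\PP$ we have $d\langle f,W^j\rangle_t=\e(V_j.f)(z_t,\xi_t)dt$. Hence
$$
\mathcal I=\int_0^Tf_t\,dW^j_t+\e\int_0^TV_j^\dagger f(z_t,\xi_t)\,dt.
$$
Jensen's inequality and \eqref{Jac} now give
$$
\EE\int_0^T\Bigl(\e V_j^\dagger f-\frac12f^2\Bigr)(z_t,\xi_t)\,dt\le\frac{n(n-1)}2\bigl(n\,\EE\log\|A_T\|+\e^2T\tr\beta\bigr).
$$

The averages over $[0,T]$ of the laws of $(z_t,\xi_t)$ all have marginal $\mu$, so they are tight. Let $\nu_\e$ be a weak limit point as $T\to\infty$. Dividing by $T$ we get
$$
\e\int V_j^\dagger f\,d\nu_\e-\frac12\int f^2d\nu_\e\le\frac12\e^2K_\e^2.
$$
Replace $f$ by $cf$ and maximize over $c\in\R$ to obtain \eqref{F1}. It\^o's formula gives $\int\mathcal L_\e f\,d\nu_\e=0$. So \eqref{F2} follows from \eqref{gen} and from \eqref{F1} applied to $V_j.f$.
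\end{proof}

\section{The limiting invariant measure}\label{sec limit}

In this section and the next we suppose that \eqref{chaos} fails, that is,
\begin{equation}\label{fail}
\liminf_{\e\to0}\lambda(\e)/\e^2<\infty.
\end{equation}
We say that a Radon measure $\tau$ on a manifold is \emph{differentiable along} a smooth vector field $Y$ if there is $g\in L^1_{\rm loc}(\tau)$ with
\begin{equation}\label{diff}
\int Y.f\,d\tau=-\int fg\,d\tau\qquad\mbox{for all }f\in C_c^\infty.
\end{equation}
Then $\tau$ is also differentiable along $aY$ for any smooth function $a$, with $g$ replaced by $ag+Y.a$. It is differentiable along the pull-back of $Y$ by any diffeomorphism preserving $\tau$, and along locally finite sums of such fields.

By \eqref{fail} there is a sequence $\e\to0$ along which $K_\e\le K<\infty$ and $\nu_\e$ converges weakly to a probability $\nu$ with marginal $\mu$. Passing to the limit in \eqref{F1} and \eqref{F2} gives
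$$
\left|\int V_j^\dagger f\,d\nu\right|\le K\|f\|_{L^2(\nu)},\qquad\int\widetilde X.f\,d\nu=0.
$$
So the measure $\tau=\rho^{-1}\nu$, whose marginal on $M$ is Lebesgue measure, is invariant under the complete flow of $\widetilde X$. By the Riesz representation theorem it is differentiable along each $V_j$.

\subsection{Decomposition into blocks}

The matrices $D^2\U(x)$ are symmetric, so $\R^d$ is an orthogonal sum of minimal non-zero subspaces $E$ that are invariant under all of them. We call the subspaces $F=E\times E$ of $\R^n$ \emph{blocks}. Each block is preserved by every $D\Phi_t(z)$. A block is \emph{harmonic} if $D^2\U(x)|_E$ does not depend on $x$, and \emph{anharmonic} otherwise.

\begin{lemma}\label{lem harm}
If $F$ is harmonic then $D\Phi_t(z)|_F$ is bounded uniformly in $t$ and $z$.
\end{lemma}

\begin{proof}
By minimality $E=\R e$ for a unit vector $e$, and $\partial_e^2\U$ is a constant $a$. Let $\psi\ge0$ be a smooth non-increasing function on $\R$ that vanishes for large arguments. Integration by parts gives
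$$
a\int_Q\psi(\U)\,dx=-\int_Q\psi'(\U)(\partial_e\U)^2dx.
$$
By (H1) the right side is positive for a suitable $\psi$. So $a>0$, and $D\Phi_t|_F$ is the flow of $\ddot u=-au$.
\end{proof}

\begin{lemma}\label{lem family}
For each block $F$ there is a Borel family $\{\nu_z:z\in M\}$ of probabilities on the projective space $P(F)$ with the following properties.

{\rm(i)} For each $t$ we have $D\Phi_t(z)_*\nu_z=\nu_{\Phi_t(z)}$ for almost every $z$.

{\rm(ii)} The measure $\tau_F=\nu_z(dv)\,dz$ is differentiable along each $V_j$.

{\rm(iii)} There are smooth maps $C_1,\dots,C_n$ from $M$ to the endomorphisms of $F$ such that $\tau_F$ is differentiable along each field $\partial/\partial z_i+C_i(z)^\sharp$.
\end{lemma}

\begin{proof}
The first subspace of a flag $\xi$ that meets $F$ non-trivially meets it in a line $\kappa(\xi)$. The map $\kappa:\Fl\to P(F)$ is Borel and commutes with all invertible matrices preserving $F$. Let $\tau_F$ be the image of $\tau$ under $(z,\xi)\mapsto(z,\kappa(\xi))$. It is invariant under the lifted Hamiltonian flow, which gives (i).

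Apply \eqref{diff} to $\tau$ with $Y=V_j$ and $f=a(z)b(\xi)$. For fixed $a$ both sides are integrals of $b$ against finite signed measures. The identity therefore holds for all bounded Borel $b$, and in particular for smooth functions of $\kappa(\xi)$. Any test function on $M\times P(F)$ is a $C^1$ limit of sums of products with supports in a fixed compact set. This proves (ii), with $g$ replaced by its conditional expectation given $(z,\kappa(\xi))$.

By invariance, $\tau_F$ is differentiable along the lifts of the fields $D\Phi_t(z)^{-1}V_j$, $t\in\R$. The $k$th derivative of such a field at $t=0$ is $\ad_X^kV_j$. So by (H2a), near any point of $M$ some $n$ of these fields form a frame. Express $\partial/\partial z_i$ in this frame, take the same linear combination of the lifts, and use a partition of unity on $M$. This gives (iii).
\end{proof}

\subsection{No mass on subspaces}

\begin{lemma}\label{lem proper}
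If $F$ is anharmonic then, for almost every $z$, the measure $\nu_z$ gives zero mass to every proper subspace of $F$.
\end{lemma}

\begin{proof}
Suppose not. Let $l<\dim F$ be the least dimension such that $\nu_z$ charges an $l$-dimensional subspace for a non-null set of $z$. After changing $\nu_z$ on a null set, we may assume that it never charges a subspace of smaller dimension. Then $l$ independent lines with law $\nu_z$ almost surely span an element of the Grassmannian $\Gr_l(F)$. Let $\pi_z$ be the law of this span, and let $\pi=\pi_z(d\Pi)\,dz$. The Borel set
$$
\mathcal A=\{(z,\Pi):\pi_z(\{\Pi\})>0\}
$$
has at most countably many points over each $z$, and $\pi(\mathcal A)>0$. Fix a point $c_0$ in the support of $\pi|_{\mathcal A}$.

By Lemma \ref{lem rank}, the Lie algebra generated by $\widetilde X,V_1,\dots,V_r$ has rank greater than $n$ everywhere on $M\times\Gr_l(F)$. These generators cannot all be tangent to a submanifold of dimension at most $n$. So, adding one transverse generator at a time as in Krener \cite{Kre}, we can choose $Y_1,\dots,Y_{n+1}$ among them such that, with
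$$
\Theta_s=e^{s_{n+1}Y_{n+1}}\circ\dots\circ e^{s_1Y_1},\qquad s\in\R^{n+1},
$$
the map $s\mapsto\Theta_s(c_0)$ has rank $n+1$ at some $s$. The same is then true of $s\mapsto\Theta_s(c)$ for all $c$ in an open neighborhood $G$ of $c_0$.

Fix $c\in G$. The flows are complete and real analytic. So outside a closed null set of parameters, $s\mapsto\Theta_s(c)$ is an immersion and its projection to $M$ has constant rank, which is at most $n$. Near such a parameter the immersion is injective, and the level sets of the projection form a smooth foliation with leaves of positive dimension. Each leaf contains at most countably many $s$ with $\Theta_s(c)\in\mathcal A$. Hence $\{s:\Theta_s(c)\in\mathcal A\}$ is a null set. By Fubini's theorem,
\begin{equation}\label{null}
\pi\bigl(G\cap\Theta_s^{-1}\mathcal A\bigr)=0\qquad\mbox{for almost every }s.
\end{equation}

On the other hand, integrating \eqref{diff} along the translations generated by $V_j$ shows that the total variation norm $\|\nu_{z+uV_j}-\nu_z\|$ tends to $0$ in $L^1_{\rm loc}(M)$ as $u\to0$. Also $\|\pi_{z'}-\pi_z\|\le l\|\nu_{z'}-\nu_z\|$, and $\pi$ is invariant under the flow of $\widetilde X$. Therefore $(\Theta_s)_*\pi\to\pi$ in total variation on compact sets as $s\to0$. Choose a compact set $\mathcal A_0\subset\mathcal A\cap G$ with $\pi(\mathcal A_0)>0$. For all small $s$ we have $\Theta_s^{-1}\mathcal A_0\subset G$ and $\pi(\Theta_s^{-1}\mathcal A_0)>0$. This contradicts \eqref{null}.
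\end{proof}

\section{Bounds on the derivative of the Hamiltonian flow}\label{sec bound}

It goes back to Furstenberg \cite{Fur} that a measure on projective space which charges no proper subspace has a compact stabilizer. The next result is a version of this fact that keeps track of regularity in $z$.

\begin{proposition}\label{prop cutoff}
Suppose \eqref{fail} holds. Then there are functions $\chi_R\in W^{1,1}_{\rm loc}(M)$ and constants $c_R$, for $R=1,2,\dots$, such that
\begin{equation}\label{chi1}
0\le\chi_R\le1,\qquad\chi_R\to1\mbox{ in }W^{1,1}_{\rm loc}(M)\mbox{ as }R\to\infty,
\end{equation}
and for every $t\in\R$
\begin{equation}\label{chi2}
\|D\Phi_t(z)\|\le c_R\qquad\mbox{for almost every $z$ with }\chi_R(z)\chi_R(\Phi_t(z))>0.
\end{equation}
\end{proposition}

\begin{proof}
It suffices to treat each block separately and multiply the resulting functions. Harmonic blocks are covered by Lemma \ref{lem harm}. Let $F$ be an anharmonic block, of dimension $k$.

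A \emph{projective frame} is a point $\mathbf v=(v_0,\dots,v_k)$ of $P(F)^{k+1}$ in which any $k$ of the lines span $F$. Frames form an open set. By Lemma \ref{lem proper} this set has full measure under $\boldsymbol\nu_z=\nu_z^{\otimes(k+1)}$ for almost every $z$. Fix one frame $\mathbf v^0$. Every frame is $g\mathbf v^0$ for a linear map $g$ of $F$ with $|\det g|=1$, and $g$ is unique up to sign. Using the Hilbert--Schmidt norm, define $\gamma(g\mathbf v^0)=\log\|g\|_{HS}$. The function $\gamma$ is smooth on the set of frames, has compact sublevel sets, and satisfies $|C^\sharp.\gamma|\le2\|C\|$.

Choose a smooth $\psi:\R\to[0,1]$ equal to $1$ on $(-\infty,-1]$ and to $0$ on $[0,\infty)$. Let $b_R=\psi(\gamma-R)$, extended by zero to a smooth function on $P(F)^{k+1}$, and let
$$
u_R(z)=\int b_R\,d\boldsymbol\nu_z,\qquad\chi_R=(2u_R-1)^+.
$$

Suppose $\chi_R(z)\chi_R(\Phi_t(z))>0$, and that $A=D\Phi_t(z)|_F$ carries $\nu_z$ to $\nu_{\Phi_t(z)}$. The events $\{\gamma(\mathbf v)<R\}$ and $\{\gamma(A\mathbf v)<R\}$ both have $\boldsymbol\nu_z$ probability greater than $1/2$, so they share a frame $g\mathbf v^0$. Since $DX|_F$ has trace zero, $\det A=1$. Therefore
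$$
\|A\|\le\|Ag\|\,\|g^{-1}\|\le\|Ag\|\,\|g\|^{k-1}\le e^{kR}.
$$
With Lemma \ref{lem family}(i) this proves \eqref{chi2}.

For \eqref{chi1}, let $g_i$ be the function in \eqref{diff} for the $i$th field of Lemma \ref{lem family}(iii). Testing with $a(z)b(v)$ shows that, for smooth $b$ on $P(F)$, the bounded function $z\mapsto\int b\,d\nu_z$ is in $W^{1,1}_{\rm loc}$, with $i$th partial derivative $\int(C_i^\sharp.b+g_ib)\,d\nu_z$. The product rule then gives
$$
\frac\partial{\partial z_i}\int b\,d\boldsymbol\nu_z=\int\Bigl(C_i(z)^\sharp.b+b\sum_{a=0}^kg_i(z,v_a)\Bigr)d\boldsymbol\nu_z
$$
for products $b=b_0(v_0)\cdots b_k(v_k)$. By $C^1$ approximation this holds for all smooth $b$ on $P(F)^{k+1}$. Take $b=b_R-1$. At each frame the integrand vanishes for large $R$, and it is bounded by $2\|\psi'\|_\infty\|C_i(z)\|+\sum_a|g_i(z,v_a)|$. Dominated convergence gives $u_R\to1$ in $W^{1,1}_{\rm loc}$, and \eqref{chi1} follows.
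\end{proof}

\section{The mean action}\label{sec action}

Let $S_t=\int_0^tL\circ\Phi_s\,ds$ be the action. The Lie derivative of the form $y\cdot dx$ along $X$ is $dL$, so
\begin{equation}\label{dS}
dS_t=\Phi_t^*(y\cdot dx)-y\cdot dx.
\end{equation}
If $D\Phi_t$ were bounded everywhere then $\nabla S_t/t$ would tend to zero locally uniformly, and the mean action $\lim S_t/t$ would be constant. The principle that differences of action force growth of the derivative is familiar in symplectic geometry, see Polterovich \cite{Pol}.

A bound on $D\Phi_t$ off a set of small measure is not enough for this argument, because the mean action could jump across the exceptional set. Even with \eqref{chi1} there is a difficulty. The exceptional set in \eqref{chi2} includes the preimage of $\{\chi_R=0\}$ under $\Phi_t$, and pulling back can multiply $|\nabla\chi_R|$ by the large constant $c_R$. We get around this by a weighted average over $t$, chosen so that $c_R$ disappears from the final estimate.

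\begin{theorem}\label{thm rigid}
Suppose there are functions $\chi_R$ satisfying \eqref{chi1} and \eqref{chi2}. Then statements {\rm(i)}, {\rm(ii)} and {\rm(iii)} of Theorem \ref{thm main} hold.
\end{theorem}

\begin{proof}
\emph{Step 1: the mean action is constant.} Fix $h>h_0$. The set $M_h=\{H<h\}$ is open, relatively compact and invariant. In this step all integrals in $z$ are over $M_h$, with respect to Lebesgue measure. For $f\in L^1(M_h)$ let $\overline f$ be its time average under $\Phi_t$. By the ergodic theorem, $T^{-1}\int_T^{2T}f\circ\Phi_t\,dt\to\overline f$ almost everywhere and in $L^1$. Also
\begin{equation}\label{cond}
\int fg\,dz=\int\overline fg\,dz\qquad\mbox{if $f$ is bounded and $g$ is integrable and invariant.}
\end{equation}
Let $\Var(f)$ be the total mass in $M_h$ of the distributional gradient of $f$. It is lower semicontinuous under $L^1$ convergence. Let $\ell=\sup_{M_h}|L|$.

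Fix $R$ and write $\chi=\chi_R$ and $c=c_R$. Recall that $\nabla\chi=0$ almost everywhere on $\{\chi=0\}$. So \eqref{chi2} and \eqref{dS} give, for each $t$ and almost everywhere on $M_h$,
\begin{equation}\label{two}
\chi\,|\nabla(\chi\circ\Phi_t)|\le c\,\chi\,\bigl(|\nabla\chi|\circ\Phi_t\bigr),\qquad\chi\,(\chi\circ\Phi_t)\,|\nabla S_t|\le c',
\end{equation}
where $c'$ does not depend on $t$. For $T,\eta>0$ define
$$
w_T=\frac1T\int_T^{2T}\chi\circ\Phi_t\,dt,\qquad q_T=\frac1{w_T+\eta}\cdot\frac1T\int_T^{2T}(\chi\circ\Phi_t)\frac{S_t}t\,dt.
$$
These functions are in $W^{1,1}(M_h)$, with $|q_T|\le\ell$ and
$$
(w_T+\eta)\nabla q_T=\frac1T\int_T^{2T}\left[\Bigl(\frac{S_t}t-q_T\Bigr)\nabla(\chi\circ\Phi_t)+(\chi\circ\Phi_t)\frac{\nabla S_t}t\right]dt.
$$
Put
$$
\Delta_T=\sup_{T\le t\le2T}\Bigl|\frac{S_t}t-q_T\Bigr|\le2\ell,\qquad G_T=\frac1T\int_T^{2T}|\nabla\chi|\circ\Phi_t\,dt.
$$
Then \eqref{two} gives
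\begin{equation}\label{grad}
|\nabla(\chi q_T)|\le\ell|\nabla\chi|+\frac{c\,\chi\,\Delta_TG_T}{w_T+\eta}+\frac{c'}{\eta T}.
\end{equation}

Write $w=\overline\chi$ and $G=\overline{|\nabla\chi|}$. As $T\to\infty$ we have $G_T\to G$ in $L^1$. Since $S_t/t\to\overline L$ almost everywhere, we also have, almost everywhere,
$$
w_T\to w,\qquad q_T\to\frac{w\overline L}{w+\eta},\qquad\Delta_T\to\frac{\eta|\overline L|}{w+\eta}.
$$
Integrating \eqref{grad} and letting $T\to\infty$ we obtain
$$
\Var\left(\frac{\chi w\overline L}{w+\eta}\right)\le\ell\int|\nabla\chi|\,dz+c\,\ell\int\frac{\eta\,\chi\,G}{(w+\eta)^2}\,dz.
$$
The function $G/(w+\eta)^2$ is invariant, so by \eqref{cond} we may replace $\chi$ by $w$ in the last integral. Now $\eta w/(w+\eta)^2$ is at most $1/4$ and tends to $0$ at every point as $\eta\to0$. So the last integral tends to $0$. Also $\int_{\{w=0\}}\chi\,dz=0$ by \eqref{cond}, so $\chi w/(w+\eta)\to\chi$ almost everywhere. Therefore
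$$
\Var(\chi_R\overline L)\le\ell\int|\nabla\chi_R|\,dz.
$$
This bound does not involve $c_R$. Letting $R\to\infty$ gives $\Var(\overline L)=0$. Since $h$ is arbitrary and $M$ is connected, $\overline L$ is almost everywhere equal to a constant, which we call $-h_1$.

\emph{Step 2: proof of {\rm(ii)} and {\rm(iii)}.} Let $v(h)=\vol\{z\in M:H(z)\le h\}$. For $f\in C_c^\infty(\R)$ put $f_1(h)=\int_h^\infty f$. Integration by parts in $y$ gives
$$
\int_M|y|^2f(H)\,dz=d\cdot\int_Mf_1(H)\,dz=d\cdot\int_\R f(h)v(h)\,dh.
$$
By Step 1 and \eqref{cond} we have $\int_M(L+h_1)f(H)\,dz=0$. Since $L=|y|^2-H$, this says that
$$
(h-h_1)v'(h)=d\cdot v(h)
$$
in the sense of distributions. So on each side of $h_1$ the function $v$ is a multiple of $|h-h_1|^d$. But $v(h)=0$ for $h<h_0$ and $v(h)>0$ for $h>h_0$. Hence $h_1=h_0$, which proves (ii), and $v(h)$ is a multiple of $(h-h_0)^d$ for $h>h_0$. It follows that $\int_Me^{-sH}dz$ is a multiple of $s^{-d}e^{-sh_0}$, and so $\int_Qe^{-s\U}dx$ is a multiple of $s^{-d/2}e^{-sh_0}$. Uniqueness of Laplace transforms gives \eqref{DP}.

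\emph{Step 3: proof of {\rm(i)}.} This compactness argument is in the spirit of Zimmer \cite{Zim}. Let $f\in C_c^\infty(M_h)$. The functions $\chi_R\cdot\bigl((\chi_Rf)\circ\Phi_t\bigr)$, $t\in\R$, are uniformly bounded and supported in a fixed compact set. By \eqref{chi2} they are bounded in $W^{1,1}$. So by Rellich's theorem they form a relatively compact subset of $L^2(\mu)$. Their distance in $L^2(\mu)$ from $f\circ\Phi_t$ is at most $2\|f\|_\infty\|1-\chi_R\|_{L^2(\mu)}$, which tends to $0$ as $R\to\infty$. Thus a dense set of $f\in L^2(\mu)$ have relatively compact orbits, and this is equivalent to pure point spectrum.
\end{proof}

\section{Proof of Theorem \ref{thm main}}\label{sec proof}

\begin{proof}[Proof of Theorem \ref{thm main}]
If \eqref{chaos} fails then \eqref{fail} holds. Proposition \ref{prop cutoff} provides the functions $\chi_R$, and Theorem \ref{thm rigid} gives (i), (ii) and (iii).
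\end{proof}

\begin{proof}[Proof of Corollary \ref{cor poly}]
Both (H1) and (H2) hold. If $\U$ is quadratic then \eqref{A} is a linear oscillator with constant positive definite stiffness and friction matrices, so $\lambda(\e)<0$. Otherwise we use
\begin{equation}\label{scale}
h^{-d/2}\vol\{\U\le h\}=\vol\{x:\U(\sqrt h\,x)\le h\}.
\end{equation}
For $h\ge1$ the sets on the right lie in a fixed ball. As $h\to\infty$ we have $\U(\sqrt h\,x)/h\to\infty$ wherever the top degree part of $\U$ is non-zero, and so for almost every $x$. Thus \eqref{scale} tends to $0$, and \eqref{DP} fails.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor cases}]
In case (a) the quantity \eqref{scale} tends to $0$ or to $\infty$. In case (b) the left side of \eqref{DP} is bounded. In case (c), Taylor's formula at the degenerate minimum $x_*$ and Fatou's lemma give
$$
\liminf_{s\downarrow0}s^{-d/2}\vol\{\U\le h_0+s\}\ge\vol\{u:u\cdot D^2\U(x_*)u<2\}=\infty.
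$$
So \eqref{DP} fails in each case.
\end{proof}

\begin{remark}\label{rem transl}
Suppose $\sigma$ is a multiple of the identity, and $\U$ is non-constant and satisfies (H1) except that $E_0=\{e:e\cdot\nabla\U\equiv0\}\ne\{0\}$. This is the case for pair interactions in a periodic box. Since the level sets of $\U$ are compact, the closure of the image of $E_0$ in $\R^d/\Lambda$ is a compact torus. It preserves $Q$ and $\U$, so its Lie algebra is $E_0$. The process on the quotient by this torus is again of the form \eqref{sde} and satisfies (H1) and (H2). Its derivative is a diagonal block of $A_t$, so its exponent is a lower bound for $\lambda(\e)$. Hence Corollary \ref{cor cases}(b) and Theorem \ref{thm rate}(a) remain true for such potentials.
\end{remark}

\begin{remark}\label{rem iso}
Let $Q=(0,\infty)$ and $\U(x)=(x^2+x^{-2})/2$. Then (H1) and (H2) hold, and $\vol\{\U\le h\}=\sqrt{2(h-1)}$. For a solution $(v_1,v_2)$ of the linearized equation put $a=xv_2-yv_1$ and $b=2v_1/x$. Then
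$$
da=\Bigl(-\frac{2b}{x^2}-\e^2\beta a\Bigr)dt-\frac{\e\sigma xb}2\,dW_t,\qquad db=\frac{2a}{x^2}\,dt.
$$
So the drift of $\log(a^2+b^2)$ is at most $\e^2\sigma^2x^2/4$. The change of frame and its inverse have $\mu$-integrable logarithmic norms. Therefore $\lambda(\e)\le\frac18\e^2\sigma^2\int x^2d\mu$, and \eqref{chaos} fails.
\end{remark}

\section{Proof of Theorem \ref{thm rate}}\label{sec KAM}

Use $(\varphi,\omega)$ as coordinates on the image of $\Psi$, and write
$$
X=\omega\cdot\partial_\varphi+X',\qquad V_j=a_j\cdot\partial_\varphi+b_j\cdot\partial_\omega.
$$
By \eqref{KAM} the field $X'$ vanishes on $\T^d\times\mathcal C$. A smooth function vanishing on $\mathcal C$ has zero Taylor series at every Lebesgue density point of $\mathcal C$. So, after replacing $\mathcal C$ by a compact subset of positive measure, we may assume that $X'$ vanishes to infinite order on $\T^d\times\mathcal C$. We may also assume that every $\omega\in\mathcal C$ has rationally independent components.

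The following lemma says that the effect of the noise on the frequencies varies in every direction along a typical torus. It plays the role of the positivity of the function $G_2$ in \cite{Bax26}.

\begin{lemma}\label{lem kick}
For almost every $\omega\in\mathcal C$ there is no $u\in\R^d\setminus\{0\}$ such that $(u\cdot\partial_\varphi)b_j(\varphi,\omega)=0$ for all $\varphi$ and $j$.
\end{lemma}

\begin{proof}
Suppose such a $u$ exists for some $\omega\in\mathcal C$, and put $Z=u\cdot\partial_\varphi$. We work on the torus $\T^d\times\{\omega\}$. There $D\Phi_t$ fixes $\partial_{\varphi_i}$ and sends $\partial_{\omega_i}$ to $\partial_{\omega_i}+t\partial_{\varphi_i}$. The form $\Omega=\sum dx_i\wedge dy_i$ is invariant, and every orbit is dense in the torus. So $\Omega(\partial_{\varphi_i},\partial_{\varphi_l})$ is constant. It must be zero, because otherwise $\Omega_{il}=\Omega(\partial_{\varphi_i},\partial_{\omega_l})$ would grow linearly along orbits. Hence $\Omega_{il}$ is constant too. Now
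$$
\sigma_j\cdot\partial_{\varphi_i}x=\Omega(\partial_{\varphi_i},V_j)=\sum_l\Omega_{il}(b_j)_l.
$$
Applying $Z$, we see that $\sigma_j\cdot(Z.x)=\Omega(Z,V_j)$ is constant on the torus.

If $\Lambda=\{0\}$ then $\sigma_j\cdot x$ is single valued, so this constant is zero. By invariance $\Omega(Z,D\Phi_t^{-1}V_j)=0$ for all $t$. Differentiating in $t$ gives $\Omega(Z,\ad_X^kV_j)=0$ for all $k$ and $j$. Then (H2a) gives $Z=0$, a contradiction.

If $\sigma$ is invertible then $Z.x$ is a constant vector $e$, and $Z.y=Z.(X.x)=X.(Z.x)=0$. So $Z=(e,0)$ with $e\ne0$, and the torus is invariant under translation by the closure of $\R e$ in $\R^d/\Lambda$. This closure is a non-trivial compact connected group. It therefore contains the image of $\R e'$ for some $e'\in\Lambda\setminus\{0\}$. Since $H$ is constant on the torus, $e'\cdot\nabla\U$ vanishes on it. By (H1) the zero sets of the countably many analytic functions $e'\cdot\nabla\U$ have measure zero. So this can happen only for a null set of $\omega$.
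\end{proof}

\begin{proof}[Proof of Theorem \ref{thm rate}]
Write $\delta=\e^{2/3}$. If \eqref{rate} fails then by \eqref{K} there is a sequence $\e\to0$ along which
\begin{equation}\label{small}
\delta K_\e\to0.
\end{equation}
We use the scaling of Pinsky and Wihstutz \cite{PW88}, as in \cite{BG02} and \cite{Bax26}. Represent the tangent vector $v_1\cdot\partial_\varphi+v_2\cdot\partial_\omega$ by $w=(w_1,w_2)=(\delta v_1,v_2)$. This multiplies the upper right block of a matrix by $\delta$ and the lower left block by $\delta^{-1}$. Let $[w]\in P(\R^n)$ represent the first line of a flag, and put
$$
N_0=\begin{bmatrix}0&I\\0&0\end{bmatrix},\qquad N_j(\varphi,\omega)=\begin{bmatrix}0&0\\\partial_\varphi b_j(\varphi,\omega)&0\end{bmatrix},\quad1\le j\le r.
$$
Choose a smooth function $\zeta=\zeta_\delta(\omega)$ with values in $[0,1]$ that equals $1$ on $\mathcal C$, is supported within distance $\delta^{1/2}$ of $\mathcal C$, and has $|\nabla\zeta|=\OO(\delta^{-1/2})$. On its support $X'$ and $DX'$ are $\OO(\delta^3)$. So for a fixed smooth function $f(\varphi,\omega,[w])$ we have, uniformly,
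\begin{align*}
\widetilde X.(\zeta f)&=\zeta\bigl(\omega\cdot\partial_\varphi f+\delta N_0^\sharp.f\bigr)+\OO(\delta^2),\\
\delta V_j^\dagger(\zeta f)&=\zeta N_j^\sharp.f+\OO(\delta^{1/2}).
\end{align*}
Both $V_j.(\zeta f)$ and $B^\sharp.(\zeta f)$ are $\OO(\delta^{-1})$.

Apply Proposition \ref{prop entropy} to $\zeta f$. Since $\e^2=\delta^3$, the right side of \eqref{F2} is $\OO(\delta^2(1+K_\e))$. Using \eqref{small} we get
\begin{equation}\label{blow}
\int\zeta\bigl(\omega\cdot\partial_\varphi f+\delta N_0^\sharp.f\bigr)d\nu_\e=o(\delta),\qquad\int\zeta N_j^\sharp.f\,d\nu_\e=o(1).
\end{equation}
Along a subsequence, the images of $\zeta\nu_\e$ in the variables $(\varphi,\omega,[w])$ converge weakly to a finite measure $\pi$. Its marginal in $(\varphi,\omega)$ is the restriction of $\mu$ to $\T^d\times\mathcal C$.

By \eqref{blow} the measure $\pi$ is invariant under the flow of $\omega\cdot\partial_\varphi$. This flow is uniquely ergodic on each torus, so $\pi=d\varphi\otimes\pi'$ for a measure $\pi'$ on $\mathcal C\times P(\R^n)$. Next take $f$ independent of $\varphi$ in the first relation of \eqref{blow}, and divide by $\delta$. This shows that $\pi'$, and hence $\pi$, is invariant under the flow of $N_0^\sharp$. By the second relation, $\pi$ is also invariant under the flows of $N_1^\sharp,\dots,N_r^\sharp$.

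Since $N_j^2=0$, these flows are $[w]\mapsto[w+sN_jw]$. If $N_jw\ne0$ then the orbit converges to $[N_jw]\ne[w]$ and is not recurrent. By Poincar\'e recurrence, $N_jw=0$ holds $\pi$-almost everywhere for $0\le j\le r$. For $j=0$ this says that $w_2=0$, so that $w_1\ne0$. For $j\ge1$ it says that $(w_1\cdot\partial_\varphi)b_j=0$. By the product form of $\pi$ and continuity, for $\pi'$-almost every $(\omega,[w])$ this holds for all $\varphi$. The marginal of $\pi'$ in $\omega$ is equivalent to Lebesgue measure on $\mathcal C$, so we have contradicted Lemma \ref{lem kick}. This proves \eqref{rate}.

For (a) and (b) we use the KAM theorem in the following form, see P\"oschel \cite{Pos} and Popov \cite[Theorem 1.1, Corollary 1.2 and the discussion following it]{Pop}. A real analytic Hamiltonian has a KAM family if it is a sufficiently small analytic perturbation of an integrable Hamiltonian $H^0(I)$ with $\det D^2H^0\ne0$. The same is true if it has an elliptic equilibrium with a non-degenerate Birkhoff normal form as in (b). (For $d=1$ both statements follow from action-angle coordinates.) This covers (b). In case (a), the substitution $y=sy'$ and a change of time scale replace $H$ by $|y'|^2/2+s^{-2}\U(x)$, and the first statement applies for large $s$.
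\end{proof}

\appendix

\section{Appendix}\label{sec appendix}

\subsection{Reversibility and ergodicity}

The following facts are standard. We include the argument because $Q$ is a general open set.

\begin{lemma}\label{lem basic}
Let $\e>0$. Solutions of \eqref{sde} exist for all time. If $z_0\sim\mu$ then $\{(x_{T-t},-y_{T-t}):0\le t\le T\}$ has the same law as $\{z_t:0\le t\le T\}$. The measure $\mu$ is invariant and ergodic. The limit \eqref{lam} exists almost surely for every $z_0$, and in $L^1$ when $z_0\sim\mu$, with the same constant value.
\end{lemma}

\begin{proof}
The drift of $H(z_t)$ is at most $\e^2\tr(\sigma\sigma^T)/2$, and $H$ has compact sublevel sets. So there is no explosion, either with or without the friction term.

Without friction, the flow for each noise path preserves volume, and the reversed path solves the same equation driven by $W_T-W_{T-t}$. Hence the frictionless path measure started from Lebesgue measure is invariant under the reversal. By Girsanov's theorem and It\^o's formula for $H$, the law of \eqref{sde} started from $\mu$ has density
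$$
\mbox{const}\cdot\exp\left(-\frac\theta2\bigl(H(z_0)+H(z_T)\bigr)-\frac{\e^2\theta^2}8\int_0^T|\sigma^Ty_t|^2dt\right)
$$
with respect to that measure. This density is also invariant under the reversal. This proves the second assertion and the invariance of $\mu$.

Let $X_0$ be the drift in \eqref{sde}. In the Lie algebra generated by $X_0,V_1,\dots,V_r$ take the ideal generated by the $V_j$, and consider its span over $C^\infty(M)$. This span contains $X-X_0=\frac12\e^2\theta\sum_j(\sigma_j\cdot y)V_j$, so it is closed under $\ad_X$. Thus (H2a) implies the parabolic H\"ormander condition. By H\"ormander's theorem \cite{Hor}, the function $z\mapsto P_1(z,N)$ is continuous for every Borel set $N$. If $N$ is invariant then this function takes only the values $0$ and $1$, so it is constant on the connected set $M$. Hence $\mu$ is ergodic. If $\mu(N)=0$ then the function vanishes identically, so $P_1(z,\cdot)\ll\mu$ for every $z$. Finally $\|DX\|\in L^1(\mu)$ by (H1), and the statements about \eqref{lam} follow from the subadditive ergodic theorem.
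\end{proof}

\subsection{Lie brackets}

\begin{lemma}\label{lem rank}
Let $F=E\times E$ be an anharmonic block and let $0<l<\dim F$. The Lie algebra generated by $\widetilde X,V_1,\dots,V_r$ has rank greater than $n$ at every point of $M\times\Gr_l(F)$.
\end{lemma}

\begin{proof}
By (H2b) this Lie algebra contains the constant fields on $M$, and hence the lifts of all the partial derivatives $\partial^\alpha X$. The constant fields contribute rank $n$. If the rank at $(z,\Pi)$ is only $n$, then $\partial^\alpha DX(z)\Pi\subset\Pi$ for every multi-index $\alpha$. By analyticity, $\Pi$ is then invariant under $DX(z')$ for all $z'\in M$. We show that this forces $\Pi=F$.

Write $K(x)=D^2\U(x)|_E$. Then $\Pi$ is invariant under the maps $(u,v)\mapsto(v,-K(x)u)$. Composing two of them, we see that it is invariant under
$$
(u,v)\mapsto(K(x')u,K(x)v),\qquad x,x'\in Q.
$$
So the subspaces
$$
E_1=\{u:(u,v)\in\Pi\mbox{ for some }v\},\quad E_2=\{u:(u,0)\in\Pi\},\quad E_3=\{v:(0,v)\in\Pi\}
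$$
are invariant under every $K(x)$, and each of them is $\{0\}$ or $E$. Since $\Pi\ne\{0\}$, and $(0,v)\in\Pi$ implies $(v,0)\in\Pi$, we have $E_1=E$. By subtraction, $E_2$ contains $(K(x')-K(x))E$. This is non-zero for some $x,x'$, so $E_2=E$. Then $E_3$ contains $K(x)E$ for all $x$, so $E_3=E$. Hence $\Pi=F$, which contradicts $l<\dim F$.
\end{proof}

\begin{lemma}\label{lem chain}
The chain \eqref{chain} satisfies {\rm(H2)} when $r=1$ and $\sigma$ is a non-zero multiple of $(1,0,\dots,0)^T$.
\end{lemma}

\begin{proof}
We have
$$
[\partial_{y_i},X]=\partial_{x_i},\qquad[\partial_{x_i},X]=-\sum_{|l-i|\le1}(\partial_{x_i}\partial_{x_l}\U)\,\partial_{y_l}.
$$
For $i<d$, the coefficient of $\partial_{y_{i+1}}$ in the second bracket is $p''(x_{i+1}-x_i)$, which never vanishes. The span over $C^\infty(M)$ of the fields $\ad_X^kV_1$ is closed under $\ad_X$. So it contains $\partial_{y_1},\partial_{x_1},\partial_{y_2},\dots$ in turn, and this proves (H2a).

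Let $k$ be the degree of $p$. Taking the bracket of $\partial_{x_i}$ with $X$ a total of $k-1$ times gives a constant linear combination of the fields $\partial_{y_l}$ with $|l-i|\le1$. For $i<d$ the coefficient of $\partial_{y_{i+1}}$ is $\pm p^{(k)}\ne0$. The same induction now proves (H2b).
\end{proof}

\end{document}
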